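\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dd}{\mathsf d}
\newcommand{\eps}{\epsilon}

\title[Non-gradient fluctuations on arbitrary graphs]{Density fluctuations for non-gradient zero-range processes on arbitrary graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The equilibrium density fluctuations of zero-range processes with speed change and site disorder are shown to be asymptotically of Ornstein-Uhlenbeck type, uniformly over all connected graphs of bounded degree. Neither the gradient condition nor any form of translation invariance is assumed. Scaling limits on supercritical and critical percolation clusters follow.
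\end{abstract}

\maketitle

\section{Introduction}

Take a large irregular graph, such as a percolation cluster, and let particles hop on it at rates that depend on the nearby particles. One expects the density to fluctuate at large scales like a Gaussian field with a linear restoring force. Gon\c{c}alves and Jara \cite{GJ} proved this for the zero-range process on the supercritical cluster in dimension $d\ge3$, using the homogenization theorem of Faggionato \cite{Fag}. They observed that their Boltzmann-Gibbs principle uses little about the graph beyond its connectivity. In their model, however, the current across a bond is the discrete gradient of a function of one site. All the homogenization can then be done on a single random walk, and the same is true of Jara's work on the Sierpinski gasket \cite{Jar}. A generic change of the rates destroys this gradient condition.

Without the gradient condition one has to homogenize in the space of configurations. The standard method, due to Varadhan \cite{Var}, rests on a classification of translation invariant closed forms and on a sharp spectral gap; see \cite{KL}, \cite{VY}, the Fourier approach of \cite{Sav} and the general formulation of \cite{BS}. Equilibrium fluctuations on the lattice were obtained in this way in \cite{Lu}, \cite{Ch2}, \cite{Fun}, and the method was extended to stationary disorder in \cite{FM}, \cite{Qua}. More recently, renormalization over cubes has given algebraic rates \cite{GMN}, \cite{FGW}, \cite{GY}. All these works use Euclidean geometry, and translation invariance at least in law. Neither is available on a critical cluster.

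We show that connectivity is enough also without the gradient condition. Our systems are zero-range processes with non-decreasing, site dependent rates, multiplied on each bond by an arbitrary local function of the configuration that is bounded above and below. To such a system we attach a matrix $A$ of effective conductances, indexed by the bonds and given by a Green-Kubo variational formula. We prove that $A$ is almost of finite range, and that at large times the density field is the Ornstein-Uhlenbeck process with these conductances. The errors are uniform over all connected graphs of bounded degree. When the invariant measure is Poisson, the linearization holds with an algebraic rate whose exponent does not depend on the graph.

The many-particle problem is thus reduced to a one-particle problem. On the supercritical cluster we solve the latter and obtain a quenched limit for every $d\ge2$. On graphs that converge in the resistance metric, which is the setting for critical clusters, every limit point is an Ornstein-Uhlenbeck process, and on the critical cluster of a regular tree the limit is unique. We work throughout in equilibrium, with product invariant measures and with finite-dimensional distributions.

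The main step is a \emph{localization lemma}, which takes the place of the classification of closed forms. It says that the many-particle corrector is close to a sum of local functions. We cut the corrector off in time, along the heat flow of the process without speed change, so that no boxes and no uniform spectral gap are needed. The remainder is controlled by a Bochner inequality of the kind used for spectral gaps by Boudou, Caputo, Dai Pra and Posta \cite{BCDP}. The argument was suggested by Thomassen's theorem that a product of two infinite graphs carries no non-constant harmonic function of finite energy (see \cite{Soa}). Indeed, the corrector involves at least two particles, and these move on a product graph.

Section \ref{s1} contains the model and the results. In Section \ref{s2} we define a corrected fluctuation field and deduce the results from a Boltzmann-Gibbs principle. That principle and the localization lemma are proved in Section \ref{s3}.

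\section{Definitions and main results}
\label{s1}

\subsection{The zero-range process with speed change}

Fix an integer $\Lambda\ge2$. A \emph{system} is a finite, connected, simple graph $(V,E)$ together with rates $g_x:\bb N_0\to[0,\infty)$, $x\in V$, and $c_e:\bb N_0^V\to[1,\Lambda]$, $e\in E$, subject to two conditions. First,
\begin{equation}
\label{G}
g_x(0)=0,\quad g_x(1)\ge\tfrac1\Lambda,\quad 0\le g_x(k+1)-g_x(k)\le\Lambda,\quad g_x(\Lambda)\ge1+\tfrac1\Lambda .
\end{equation}
Second, $c_e$ depends only on the sites of a set $S_e\supset e$ with $|S_e|\le\Lambda$, and each site lies in at most $\Lambda$ of these sets. In particular, degrees are at most $\Lambda$. The process $\eta_t$ has generator
\[
LF(\eta)=\sum_{x\in V}\ \sum_{y:\,e=\{x,y\}\in E}g_x(\eta(x))\,c_e(\eta-\delta_x)\big[F(\eta-\delta_x+\delta_y)-F(\eta)\big].
\]
Let $\nu$ be the product measure with $\nu\{\eta(x)=k\}$ proportional to $1/(g_x(1)\cdots g_x(k))$. We have normalized the fugacity to one. A non-decreasing Lipschitz rate $g$ with $g(1)>0$, at fugacity $0<\varphi<\sup g$, corresponds to $g_x=g/\varphi$. We speak of the \emph{Poisson case} when each $g_x$ is linear, the rates $c_e$ still being arbitrary.

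We write $\la\cdot\ra$ for the expectation under $\nu$, $\la F,U\ra=\la FU\ra$, $\|\cdot\|_q$ for the norm of $L^q(\nu)$, and $\|\cdot\|=\|\cdot\|_2$. Constants $C$ depend only on $\Lambda$ unless we say otherwise. By \eqref{G}, the variables $\eta(x)$ have uniform exponential tails, and their means $\rho(x)$ and variances $\chi(x)$ lie in $[1/C,C]$.

Orient each bond as $e=(e^-,e^+)$ and put
\[
\nabla f(e)=f(e^+)-f(e^-),\qquad \dd_eF(\eta)=F(\eta+\delta_{e^+})-F(\eta+\delta_{e^-}).
\]
The identity
\begin{equation}
\label{ibp}
\la g_x(\eta(x))F(\eta-\delta_x)\ra=\la F\ra
\end{equation}
shows that $\nu$ is reversible, with Dirichlet form $\mc E(F,U)=\sum_e\la c_e\,\dd_eF\,\dd_eU\ra$. Write $\mc E(F)=\mc E(F,F)$, $\mc D=\{F\in L^2(\nu):\mc E(F)<\infty\}$ and $P_t=e^{tL}$. For functions on $V$ or on $E$, $(\cdot,\cdot)$ and $|\cdot|$ denote the Euclidean product and norm. We also use $(f,h)_\chi=\sum_x\chi(x)f(x)h(x)$ and its norm $|\cdot|_\chi$.

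By \emph{distance} we mean distance in the graph that joins two sites when they lie in a common set $S_e$. The usual metric of $(V,E)$ is called \emph{graph distance}. The set $B(e,r)$ of sites within distance $r\ge1$ of $e$ has at most $C^r$ elements.

\subsection{The density fluctuations}

Start the process from $\nu$ and define
\[
Y(f)=\sum_{x\in V}f(x)\big(\eta(x)-\rho(x)\big),\qquad Y_t(f)=Y(f)(\eta_t).
\]
The \emph{effective conductance} is the symmetric $E\times E$ matrix $A$ given by
\begin{equation}
\label{GK}
(\alpha,A\alpha)=\inf\Big\{\sum_e\big\la c_e\,(\alpha(e)+\dd_eF)^2\big\ra:\ F\in\mc D,\ \la\dd_eF\ra=0\text{ for all }e\Big\}.
\end{equation}
Jensen's inequality and the choice $F=0$ give $1\le A\le\Lambda$. Let
\[
\mc A=\chi^{-1}\nabla^*A\nabla ,
\]
a non-negative self-adjoint operator for $(\cdot,\cdot)_\chi$. Our first result says that the semigroup acts on the density through $\mc A$.

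\begin{theorem}
\label{t1}
For each $\eps>0$ there is $K=K(\eps,\Lambda)$ such that every system with $|V|\ge K$ has the following properties.
\begin{itemize}
\item[i)] $\|P_tY(f)-Y(e^{-t\mc A}f)\|\le\eps|f|$ for all $t\ge K$ and $f:V\to\bb R$.
\item[ii)] $A$ is within $\eps$, in operator norm, of a symmetric matrix $A^\eps$ that vanishes on pairs of bonds at distance larger than $K$. Row $e$ of $A^\eps$ is computed from the graph and the rates within distance $K$ of $e$, by a prescription that depends only on $\eps$ and $\Lambda$.
\end{itemize}
Moreover, there is $\beta=\beta(\Lambda)>0$ such that, in the Poisson case, every system satisfies
\begin{equation}
\label{rate}
\|P_tY(f)-Y(e^{-t\mc A}f)\|\le C\min\{t,|V|\}^{-\beta}|f|,\qquad t\ge1.
\end{equation}
\end{theorem}

The second result is the central limit theorem, at an arbitrary large time scale $\tau$.

\begin{theorem}
\label{t2}
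For each $\eps>0$ and $M\ge1$ there is $K=K(\eps,M,\Lambda)$ with the following property. Take any system with $|V|\ge K$, any $\tau\ge K$, and at most $M$ pairs $(t_j,f_j)$ with $0\le t_j\le M\tau$ and $|f_j|^2+\tau|\nabla f_j|^2\le M$. Then
\[
\Big|\,\bb E\exp\Big\{i\sum_jY_{t_j}(f_j)\Big\}-\exp\Big\{-\frac12\sum_{j,l}\big(f_j,e^{-|t_j-t_l|\mc A}f_l\big)_\chi\Big\}\Big|\le\eps .
\]
\end{theorem}

For example, along any sequence of systems, finitely many orthonormal eigenfunctions of $\mc A$ with eigenvalues $(\gamma_j+o(1))/\tau$, $\gamma_j>0$, yield independent Ornstein-Uhlenbeck processes of rates $\gamma_j$ as $\tau\to\infty$.

\subsection{Percolation clusters}

Let $\mc C$ be the infinite cluster of bond percolation on $\bb Z^d$, $d\ge2$, with $p>p_c$. Let the rates on $\mc C$ be measurable, translation covariant functions of the percolation configuration and of an independent i.i.d. field. Assume that they satisfy the two conditions above, with $S_e$ at bounded Euclidean distance from $e$. Write $\mathbf E$ for the expectation over this environment, and put $\bar\chi=\mathbf E[\chi(0);0\in\mc C]$.

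Let $V_n$ be finite connected induced subgraphs of $\mc C$ containing $\mc C\cap[-nM_n,nM_n]^d$, where $M_n\to\infty$. In the rates $c_e$, sites outside $V_n$ count as empty. For a Schwartz function $G$ put $\mc Y^n_t(G)=n^{-d/2}Y_{tn^2}(G(\cdot/n))$.

\begin{theorem}
\label{t3}
There is a deterministic positive definite matrix $D$ such that, in almost every environment, the finite-dimensional distributions of $\mc Y^n$ converge to those of the centered Gaussian process with covariance
\[
\bb E\,\mc Y_t(G)\mc Y_s(H)=\bar\chi\int_{\bb R^d}G\,e^{|t-s|\nabla\cdot D\nabla}H\,dx .
\]
If the $g_x$ are uniformly bounded, the same holds for the process on all of $\mc C$.
\end{theorem}

At criticality the natural hypothesis is convergence of the effective resistance $R_n$ of the graphs $V_n$, with unit conductances. Assume that for some $r_n\to\infty$ the spaces $(V_n,R_n/r_n)$ are isometrically embedded in one compact metric space $Z$ and converge in Hausdorff distance to a set $X$ with more than one point. Assume also that the uniform probability measures $m_n$ on $V_n$ converge to a measure $m$ with support $X$. In this setting simple random walk converges to the process of a resistance form $a^0$ on $X$ \cite{Cr}. See \cite{DMMY} for planar critical percolation.

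Let $g_x=g$ be fixed, and let $c_e$ be arbitrary rates with $S_e$ at bounded graph distance from $e$. For $G\in C(Z)$ put $\mc Y^n_t(G)=|V_n|^{-1/2}Y_{tr_n|V_n|}(G)$.

\begin{theorem}
\label{t4}
i) Every subsequence has a further subsequence along which the finite-dimensional distributions of $\mc Y^n$ converge to those of a centered Gaussian process with covariance $\chi\int G\,T_{|t-s|}H\,dm$. Here $T_t$ is the Markov semigroup on $L^2(X,\chi m)$ of a Dirichlet form $a$ with $a^0\le a\le\Lambda a^0$.

ii) Let $V_n$ be the cluster of the root in critical percolation on the $b$-ary tree, $b\ge2$, conditioned to have $n$ vertices. Couple these trees so that they converge almost surely, with $r_n=\sqrt n$, to a multiple of the continuum random tree \cite{Ald}. Let $c_e$ be a fixed isomorphism invariant function of a bounded neighborhood of $e$ and of the particles in it. Then almost surely the whole sequence converges, and $a=\sigma a^0$ for a deterministic $\sigma\in[1,\Lambda]$.
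\end{theorem}

\section{The corrected fluctuation field}
\label{s2}

\subsection{The corrected field}

In \cite{GJ} the field is corrected by changing the test function. Here we also need a correction that is nonlinear in $\eta$.

A \emph{local rule} assigns a function $\psi^e$ to each bond $e$ of each system. We require that there be a range $r$ and constants $C_q$, the same for all systems, such that:
\begin{itemize}
\item $\psi^e$ depends only on the sites of $B(e,r)$;
\item $\psi^e$ is computed, in an isomorphism invariant way, from the graph and the rates within distance $r$ of the oriented bond $e$;
\item $\|\psi^e\|_q\le C_q$ for every $q<\infty$.
\end{itemize}
We then write $\psi(\alpha)=\sum_e\alpha(e)\psi^e$. By \eqref{ibp} and the Cauchy-Schwarz inequality,
\begin{equation}
\label{Lq}
\|\dd_eF\|_q+\|\dd_e^*F\|_q\le C_q\|F\|_{2q},
\end{equation}
so $\dd_e$ and its adjoint preserve such moment bounds.

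\begin{theorem}[Boltzmann-Gibbs principle]
\label{BG}
For each $\eps\in(0,1)$ there are a local rule $\psi$ and a constant $K$ such that, if $|V|\ge K$, the corrected field $F_f=Y(f)+\psi(\nabla f)$ satisfies, for all $f$ and all $U\in\mc D$,
\begin{align}
\label{b1}
\|\psi(\nabla f)\|&\le K|\nabla f|,\\
\label{b2}
|\mc E(F_f)-(\nabla f,A\nabla f)|&\le\eps|\nabla f|^2,\\
\label{b3}
|\mc E(F_f,U)-\la Y(\mc Af),U\ra|&\le\eps|\nabla f|\,\mc E(U)^{1/2}+|\mc Af|\big(\eps\|U\|+K\mc E(U)^{1/2}\big).
\end{align}
In the Poisson case there is $\beta_0=\beta_0(\Lambda)>0$ such that, for each $f$ and each $\mu\in[|V|^{-1},1]$, some $F_f\in\mc D$ with $\|F_f-Y(f)\|\le C\mu^{-1/2}|\nabla f|$ satisfies \eqref{b3} with right-hand side $C\mu^{\beta_0}|\nabla f|\mc E(U)^{1/2}$.
\end{theorem}

This theorem and part ii) of Theorem \ref{t1} are proved in Section \ref{s3}. In this section we deduce the remaining statements. We will use that
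\begin{equation}
\label{sup}
\max_x|f(x)|\le k^{-1/2}|f|+k^{1/2}|\nabla f|,\qquad k=1,\dots,|V|.
\end{equation}
Indeed, a connected set of $k$ sites containing $x$ has a site where $|f(y)|\le k^{-1/2}|f|$, and $y$ is joined to $x$ by a path of fewer than $k$ bonds.

\subsection{The linearized evolution}

We prove part i) of Theorem \ref{t1} and \eqref{rate}. Let $\lambda=1/t$, $\mc R=\lambda(\lambda-L)^{-1}$ and $\mc S=\lambda(\lambda+\mc A)^{-1}$. Take $|h|=1$ and $f=\mc Sh$. Then $|\nabla f|\le C\sqrt\lambda$ and $|\mc Af|\le C\lambda$. The function $U=F_f-\mc RY(h)$ satisfies
\[
\lambda\|U\|^2+\mc E(U)=\lambda\la F_f-Y(f),U\ra+\mc E(F_f,U)-\la Y(\mc Af),U\ra .
\]
By \eqref{b1} and \eqref{b3}, the right-hand side is at most
\[
C(\eps+K\sqrt\lambda)\sqrt\lambda\,\big(\lambda\|U\|^2+\mc E(U)\big)^{1/2}.
\]
Hence $\|U\|\le C(\eps+K\sqrt\lambda)$. Using \eqref{b1} once more, the operator $\mc RY-Y\mc S$ has norm at most $C(\eps+K\sqrt\lambda)$.

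Choose $\phi\in C_c^\infty(\bb R)$ equal to $e^{1-1/z}$ on $(0,1]$. Then $P_t=\phi(\mc R)$ and $e^{-t\mc A}=\phi(\mc S)$. Duhamel's formula gives $\|e^{is\mc R}Y-Ye^{is\mc S}\|\le C|s|\,\|\mc RY-Y\mc S\|$. Integrating against the Fourier transform of $\phi$, we obtain
\[
\|P_tY-Ye^{-t\mc A}\|\le C(\eps+Kt^{-1/2}).
\]
As $\eps$ is arbitrary, this proves i). In the Poisson case the same computation gives the bound $C(\mu^{\beta_0}+(\mu t)^{-1/2})$, and $\mu=\max\{t^{-1/2},|V|^{-1}\}$ yields \eqref{rate}.

\subsection{The Gaussian limit}

We prove Theorem \ref{t2}. It is enough to show that the difference in its statement vanishes along any sequence of data with $|V|\to\infty$ and $\tau\to\infty$. Let $\mc V$ be the spectral subspace where $\mc A\le b/\tau$. Projecting $f_j$ on $\mc V$ changes it by at most $C\sqrt{M/b}$ in norm. So we may fix $b$ and assume $f_j\in\mc V$. In this subsection $C$ may depend on $b$ and $M$.

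Let $f\in\mc V$ with $|f|\le C$, let $t\le M\tau$, and put $f_s=e^{-s\mc A}f$. We claim that
\begin{equation}
\label{mehler}
\Big\|P_te^{iY(f)}-\exp\Big\{iY(f_t)-\tfrac12\big(|f|_\chi^2-|f_t|_\chi^2\big)\Big\}\Big\|_1\longrightarrow0 .
\end{equation}
For the Gaussian process of Theorem \ref{t2}, the expression inside the norm is identically zero. By the Markov property, \eqref{mehler} therefore removes the times $t_j$ one by one, starting from the largest. We are left with a single variable $Y(f)$, $f\in\mc V$. Since $\max|f|\to0$ by \eqref{sup}, Lyapunov's central limit theorem concludes the proof.

To prove \eqref{mehler}, note that
\[
|\nabla f_s|\le C\tau^{-1/2},\qquad|\mc Af_s|\le C\tau^{-1},\qquad|\nabla\mc Af_s|\le C\tau^{-3/2}.
\]
Fix $\eps$, take $\psi$ from Theorem \ref{BG}, and set
\[
F_s=F_{f_s},\qquad\Phi_s=\exp\big\{iF_s-\tfrac12(|f|_\chi^2-|f_s|_\chi^2)\big\}.
\]
By \eqref{b1} it suffices to estimate $\|\Phi_t-P_t\Phi_0\|_1$.

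Let $\Gamma_s=\frac12(LF_s^2-2F_sLF_s)=\sum_e\Gamma_{s,e}$, where $\Gamma_{s,e}$ collects the jumps across $e$. Then $\la\Gamma_s\ra=\mc E(F_s)$. Taylor's formula gives $L\Phi_s=\Phi_s(iLF_s-\Gamma_s+Q_s)$, where $\|Q_s\|_1\le C\sum_e\|\dd_eF_s\|_3^3$. Since $\psi$ is a local rule, each $\Gamma_{s,e}$ depends on at most $C_\eps$ sites, and
\begin{equation}
\label{gam}
\sum_e\|\Gamma_{s,e}\|_4\le C_\eps|\nabla f_s|^2,\qquad\|Q_s\|_1\le C_\eps|\nabla f_s|^3 .
\end{equation}

Take $U$ with $\|U\|_\infty\le1$ and put $W_s=\Phi_sP_{t-s}U$. Then $\|W_s\|_\infty\le1$ and $\mc E(W_s)\le2\mc E(F_s)+2\mc E(P_{t-s}U)$, with moduli in the energy of a complex function. By \eqref{b2}, $\int_0^t\mc E(W_s)ds\le C$, and so $\int_0^t\mc E(W_s)^{1/2}ds\le C\sqrt\tau$. Differentiating $\la\Phi_s,P_{t-s}U\ra$ in $s$, we find
\begin{multline*}
\la\Phi_t-P_t\Phi_0,U\ra=\int_0^t\Big\{i\big[\mc E(F_s,W_s)-\la Y(\mc Af_s),W_s\ra\big]-\la i\psi(\nabla\mc Af_s)+Q_s,W_s\ra\\
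+\big[\mc E(F_s)-(\nabla f_s,A\nabla f_s)\big]\la W_s\ra+\la\Gamma_s-\la\Gamma_s\ra,W_s\ra\Big\}ds .
\end{multline*}
The first term contributes at most $C(\eps+K\tau^{-1/2})$ by \eqref{b3}. The second contributes at most $C_\eps\tau^{-1/2}$ by \eqref{b1} and \eqref{gam}, and the third at most $C\eps$ by \eqref{b2}.

The function $\Gamma_s$ need not be concentrated, because a single bond may carry much of the energy. We use instead that $W_s$ has small energy. Lemma \ref{static} i) below, applied to each $\Gamma_{s,e}-\la\Gamma_{s,e}\ra$, bounds the last contribution by $C_\eps\delta+C_{\eps,\delta}\tau^{-1/2}$ for any $\delta>0$, once $|V|$ is large. Passing to the limit along the sequence, and then letting $\delta\to0$ and $\eps\to0$, we obtain \eqref{mehler}.

\subsection{The supercritical cluster}

We prove Theorem \ref{t3}. Theorem \ref{t2} applies with $\tau=n^2$, so only the covariance has to be identified. By approximation, polarization and the continuity theorem for Stieltjes transforms, it suffices to show that for $\lambda>0$ and $H\in C_c^\infty(\bb R^d)$, with $H_n=H(\cdot/n)$,
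\begin{equation}
\label{res}
n^{-d}\big(H_n,(\lambda+n^2\mc A)^{-1}H_n\big)_\chi\longrightarrow\bar\chi\int H\,(\lambda-\nabla\cdot D\nabla)^{-1}H\,dx .
\end{equation}
We have $(1-\eps)A\le A^\eps\le(1+\eps)A$. Replacing $A$ by $A^\eps$ therefore changes the left-hand side by a factor $1+O(\eps)$. It is enough to prove \eqref{res} for $A^\eps$, with deterministic matrices $D^\eps$ that are bounded above and below uniformly in $\eps\le1/2$, and to take for $D$ a limit point as $\eps\to0$. We use Tartar's oscillating test functions; compare \cite{Fag}, \cite{MP}. The ergodic theorem will be applied to countably many fields only.

The prescription for $A^\eps$ defines a stationary matrix on $\mc C$ of bounded Euclidean range. It lies between $1-\eps$ and $\Lambda+\eps$, as one sees by testing on large finite subgraphs. By averaging over boxes, the same bounds hold for its action on stationary square integrable functions of the bonds of $\mc C$. Denote the inner product of this space by $[\cdot,\cdot]$.

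Let $\alpha_i$ be the gradient of the $i$-th coordinate. Let $\bar\alpha_i$ minimize $[\alpha,A^\eps\alpha]$ over the closure of $\{\alpha_i+\nabla w\}$, with $w$ bounded and stationary. The current $J_i=A^\eps\bar\alpha_i$ satisfies $\nabla^*J_i=0$. Put $\sigma_{il}=[J_i,\alpha_l]=[\bar\alpha_i,A^\eps\bar\alpha_l]$. The matrix $\sigma$ is at most $\Lambda+\eps$. It is at least $1-\eps$ times the effective conductivity of $\mc C$, which is positive \cite{BB}, \cite{MP}.

Let $u_n$ solve $\lambda\chi u_n+n^2\nabla^*A^\eps\nabla u_n=\chi H_n$ on $V_n$. Then $|u_n|^2+n^2|\nabla u_n|^2=O(n^d)$. Along a subsequence there is $u\in L^2(\bb R^d)$ such that
\begin{equation}
\label{two}
n^{-d}\sum_xu_n(x)\phi(x/n)h(x)\longrightarrow\mathbf E[h(0)]\int u\phi\,dx,\qquad\phi\in C_c^\infty(\bb R^d),
\end{equation}
for $h=1_{\mc C}$. If $h=\nabla^*\alpha$ with $\alpha$ bounded and stationary, then $\mathbf E[h(0)]=0$ and the left-hand side is $O(1/n)$, so \eqref{two} holds again. A stationary function on $\mc C$ orthogonal to all such divergences is constant on $\mc C$, and by ergodicity it is a deterministic multiple of $1_{\mc C}$. By density and the ergodic theorem, \eqref{two} holds for each stationary square integrable $h$ that vanishes off $\mc C$.

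Choose $w_i$ with $\alpha_i+\nabla w_i$ within $\delta$ of $\bar\alpha_i$. For $v\in C_c^\infty(\bb R^d)$, test the equation for $u_n$ against
\[
v_n(x)=v(x/n)+n^{-1}\sum_i\partial_iv(x/n)w_i(x).
\]
Since $A^\eps$ has bounded range,
\[
n^{2-d}(A^\eps\nabla v_n,\nabla u_n)=n^{1-d}\sum_{i,e}\partial_iv(e^-/n)J_i(e)\nabla u_n(e)+O(\delta)+o(1).
\]
Sum by parts, using $\nabla^*J_i=0$, and apply \eqref{two} to the components of $J_i$. The main term converges to $-\int u\,\nabla\cdot\sigma\nabla v\,dx$. Letting $\delta\to0$, we get
\[
\int u\,(\lambda\bar\chi v-\nabla\cdot\sigma\nabla v)\,dx=\bar\chi\int Hv\,dx .
\]
This determines $u\in L^2(\bb R^d)$. Now \eqref{two} with $h=\chi1_{\mc C}$ gives \eqref{res} with $D^\eps=\sigma/\bar\chi$.

If the $g_x$ are uniformly bounded, all jump rates are bounded and of finite range. The graphical construction then exhibits the process on $\mc C$ as the limit of the finite volume processes. The last assertion of the theorem follows by taking $V_n$ large enough for each $n$.

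\subsection{Critical clusters}

We prove Theorem \ref{t4}. Regard $a_n(f)=r_n(\nabla f,A\nabla f)$ and $a_n^0(f)=r_n|\nabla f|^2$ as functionals on $C(Z)$. Along a subsequence both $\Gamma$-converge to lower semicontinuous quadratic forms \cite[Theorems 8.5 and 11.10]{DM}. The limits $a$ and $a^0$ depend only on $f|_X$, and $a^0\le a\le\Lambda a^0$. By the definition of resistance,
\[
|f(x)-f(y)|^2\le a_n(f)R_n(x,y)/r_n,\qquad x,y\in V_n.
\]
So a sequence with bounded energy, bounded at one point or in $L^2(m_n)$, has H\"older extensions that are precompact in $C(Z)$.

This compactness has three consequences. First, $a$ is closed in $L^2(m)$. Second, the minima of $a_n(f)+\chi\int(\lambda f^2-2Hf)\,dm_n$ converge to the corresponding minimum for $a$. This is the analogue of \eqref{res} for $r_n|V_n|\mc A$. Third, for $x_n\to x$ and $y_n\to y$,
\begin{equation}
\label{Ra}
\sup_f\{2f(x_n)-2f(y_n)-a_n(f)\}\longrightarrow R^a(x,y):=\sup_f\{2f(x)-2f(y)-a(f)\}.
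\end{equation}
The function $R^a$ determines $a$. Indeed, the functionals $f(x)-f(y)$ span a dense subspace of the dual of the Hilbert space $\{a<\infty\}/\bb R$, and $R^a$ gives their inner products by polarization. In particular $R^{a^0}$ is the metric of $X$, so $a^0$ is its resistance form.

The domain of $a$ is an algebra that contains the constants and separates points, so it is dense in $C(X)$. Theorem \ref{t2}, with $\tau=r_n|V_n|$, applies to $|V_n|^{-1/2}f_n$ when $f_n$ is a recovery sequence for an element of this domain. This proves the convergence in i).

It remains to check the Markov property. Let $f_n$ be a recovery sequence for $f$ and let $\phi$ be smooth with $|\phi'|\le1$. Then $\nabla\phi(f_n)=b_n\nabla f_n$, where $b_n(e)$ is the average of $\phi'$ between $f_n(e^-)$ and $f_n(e^+)$. Since $\max|\nabla f_n|=O(r_n^{-1/2})$, the oscillation of $b_n$ at bounded distances tends to zero uniformly. By Theorem \ref{t1} ii), the commutator of $b_n$ with $A$ tends to zero in norm. By polynomial approximation the same holds for $A^{1/2}$. Hence $a_n(\phi(f_n))\le a_n(f_n)+o(1)$, and $a(\phi(f))\le a(f)$. Lower semicontinuity extends this to all contractions $\phi$.

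We turn to ii). Orient the bonds away from the root. Let $\iota_x$ be the indicator of the path from the root to $x$, and let $h(x)$ be its length. On a tree every function of the bonds is a gradient, so the left-hand side of \eqref{Ra} equals
\[
n^{-1/2}\big(\iota_{x_n}-\iota_{y_n},A^{-1}(\iota_{x_n}-\iota_{y_n})\big).
\]
By Theorem \ref{t1} ii) and polynomial approximation, $A^{-1}$ is within $\eps$ of a symmetric matrix $B$ of finite range given by a local prescription. Put $Q(x)=(\iota_x,B\iota_x)$.

In the unconditioned cluster, the expected number of vertices at height $h$ with a given property is the probability of that property in the size-biased tree with a spine of length $h$ \cite{LPP}. The pieces attached along the spine are i.i.d. In that tree $Q(x)$ is thus, up to $O(1)$, a sum of $h$ bounded, finitely dependent variables with a common mean $\gamma_\eps$. By Hoeffding's inequality, the event $|Q(x)-\gamma_\eps h|>\eps(h+\sqrt n)$ has probability at most $C_\eps e^{-\sqrt n/C_\eps}$. We sum over $h\le n$ and divide by the probability of having $n$ vertices, which is of order $n^{-3/2}$. By the Borel-Cantelli lemma, almost surely for large $n$,
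\[
|Q(x)-\gamma_\eps h(x)|\le\eps(h(x)+\sqrt n)\quad\text{for all }x\in V_n.
\]
If $z$ is the last common ancestor of $x$ and $y$, then $(\iota_x,B\iota_y)=Q(z)+O(1)$. It follows that $R^a=\gamma_\eps R^{a^0}+O(\eps)$. Hence $\gamma_\eps$ converges to a deterministic $\gamma$, and $a=a^0/\gamma$ for every subsequential limit.

\section{The Boltzmann-Gibbs principle}
\label{s3}

A \emph{form} is a family $\zeta=(\zeta_e)_{e\in E}$ of functions in $L^2(\nu)$, with $\|\zeta\|^2=\sum_e\|\zeta_e\|^2$. Examples are $\dd F=(\dd_eF)_e$ and the functions $\alpha:E\to\bb R$. Note that $\dd Y(f)=\nabla f$. We write $c\zeta=(c_e\zeta_e)_e$. Let $\mc X$ be the closure of $\{\dd F:F\in\mc D\}$. Truncating the total number of particles, we see that finitely supported functions $F$ give a dense subspace of $\mc X$.

The map $\zeta\mapsto\la\zeta\ra$ is an orthogonal projection. It preserves $\mc X$, because
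\begin{equation}
\label{mean}
\la\dd F\ra=\dd Y(u),\qquad u(x)=\la F(\eta+\delta_x)-F(\eta)\ra .
\end{equation}
It therefore commutes with the projection $\Pi$ on $\mc X$. The projection on the space $\mc X_0=\{\zeta\in\mc X:\la\zeta\ra=0\}$ is thus $\Pi_0\zeta=\Pi(\zeta-\la\zeta\ra)$.

The infimum in \eqref{GK} is the minimum of $\la c(\alpha+\xi),\alpha+\xi\ra$ over $\xi\in\mc X_0$. The minimizer $\xi(\alpha)$ is the \emph{corrector}. It is characterized by $\Pi_0c(\alpha+\xi(\alpha))=0$. Consequently $\|\xi(\alpha)\|\le\Lambda|\alpha|$ and
\begin{equation}
\label{EL}
A\alpha=\la c(\alpha+\xi(\alpha))\ra,\qquad c(\alpha+\xi(\alpha))-A\alpha\perp\mc X .
\end{equation}
Since $1\le c_e\le\Lambda$, the iteration
\begin{equation}
\label{it}
\xi_0=0,\qquad\xi_{j+1}=\xi_j-\Lambda^{-1}\Pi_0c(\alpha+\xi_j)
\end{equation}
satisfies $\|\xi(\alpha)-\xi_j\|\le\Lambda(1-\Lambda^{-1})^j|\alpha|$.

On a general graph $\Pi$ is far from local: on forms that do not depend on $\eta$, it solves the electrical problem on the whole graph. We will see that this is its only long-range effect on local forms, and this part is absent from $\Pi_0$.

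\subsection{A localization lemma}

\begin{lemma}[Localization lemma]
\label{loc}
i) For each $\eps>0$ there are a constant $K$ and a local rule $\psi$, with $\la\psi^e\ra=0$ and $\la\dd\psi^e\ra=0$, such that
\[
\|\xi(\alpha)-\dd\psi(\alpha)\|\le\eps|\alpha|
\]
for every system with $|V|\ge K$ and every $\alpha:E\to\bb R$.

ii) There is $\beta_0=\beta_0(\Lambda)>0$ such that, in the Poisson case, for each $\alpha$ and each $\mu\in[|V|^{-1},1]$, some $\psi\in\mc D$ satisfies
\[
\|\psi\|\le C\mu^{-1/2}|\alpha|,\qquad\|\xi(\alpha)-\dd\psi\|\le C\mu^{\beta_0}|\alpha| .
\]
\end{lemma}

We also need a uniform version of the classical estimates for gradient systems \cite{BR}, \cite{Ch1}. Put
\[
v_x=g_x(\eta(x))-1-\chi(x)^{-1}\big(\eta(x)-\rho(x)\big).
\]
By \eqref{ibp}, $v_x$ is orthogonal to $1$ and to $\eta(x)$.

\begin{lemma}
\label{static}
For each $m\ge1$ and $\delta>0$ there is $K$ such that the following holds if $|V|\ge K$ and $U\in\mc D$.
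\begin{itemize}
\item[i)] If $h$ has mean zero and depends on at most $m$ sites, then
$|\la h,U\ra|\le\|h\|_4(\delta\|U\|+K\|\dd U\|)$.
\item[ii)] For every $f$, $|\la\sum_xf(x)v_x,U\ra|\le|f|(\delta\|U\|+K\|\dd U\|)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $h$ depend on a set $B$ of at most $b$ sites. Let $N_B$ be the number of particles in $B$, and let $\mathbf N$ be the vector of particle numbers in the connected components of $B$. Write $h=h'+h''$ with $h'=(h-\la h|\mathbf N\ra)1\{N_B\le M\}$. Given $\mathbf N$ with $N_B\le M$, the jumps inside $B$ form an irreducible chain. Its number of states is bounded above, and its rates and weights are bounded below, in terms of $b$, $M$ and $\Lambda$. Poincar\'e's inequality and H\"older's inequality give
\begin{equation}
\label{split}
\begin{split}
|\la h',U\ra|&\le C_{b,M}\|h\|\Big(\sum_{e\subset B}\|\dd_eU\|^2\Big)^{1/2},\\
\|h''\|&\le\|\la h|\mathbf N\ra\|_1^{1/3}\|h\|_4^{2/3}+C(b/M)^{1/4}\|h\|_4 .
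\end{split}
\end{equation}

For i), let $S$ be the set of sites on which $h$ depends. Let $B$ be its neighborhood of radius $k$ in graph distance, where $2m\le k\le|V|$. Each component of $B$ has at least $k/2$ sites outside $S$. Each $\eta(x)$ takes the values $0$ and $1$ with probability at least $1/C$, so its law has a fair Bernoulli component of weight at least $1/C$. Hence the number of particles on those sites has a law that changes by at most $Ck^{-1/2}$ in total variation under a unit shift. Since $\la h\ra=0$,
\[
\|\la h|\mathbf N\ra\|_1\le Ck^{-1/2}\la|h|N_S\ra\le Cmk^{-1/2}\|h\| .
\]
Now choose first $k$ and then $M$ large in \eqref{split}.

For ii), partition $V$ into connected sets $B$ with $k\le|B|\le(\Lambda+1)k$. To do so, repeatedly cut from a rooted spanning tree a minimal descendant subtree with at least $k$ sites, and attach the remainder to an adjacent piece. Put $h_B=\sum_{x\in B}f(x)v_x$, so that $\|h_B\|_4\le C|f1_B|$. For $|\theta|\le\pi$ we have
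\[
|\la v_xe^{i\theta\eta(x)}\ra|\le C\theta^2,\qquad|\la e^{i\theta\eta(y)}\ra|\le e^{-\theta^2/C}.
\]
Fourier inversion gives $|\la h_B1\{N_B=j\}\ra|\le Ck^{-1}|f1_B|$ for every $j$. We sum this over $|j-\la N_B\ra|\le k^{3/4}$, and use the Cauchy-Schwarz and Chebyshev inequalities for the other values of $j$. The result is $\|\la h_B|N_B\ra\|_1\le Ck^{-1/4}|f1_B|$. For large $k$ and $M$, \eqref{split} then gives $\|h_B''\|\le\delta|f1_B|$. The $h_B''$ are independent and centered, so their sum has norm at most $\delta|f|$. The bounds on $\la h_B',U\ra$ are summed by the Cauchy-Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{BG} and of Theorem \ref{t1} ii)]
Take $\psi$ from Lemma \ref{loc} i), with $\eps/\Lambda$ in place of $\eps$. Each $\psi^e$ is centered and independent of all but boundedly many of the others, which gives \eqref{b1}. The form $\zeta=\dd\psi(\nabla f)-\xi(\nabla f)$ lies in $\mc X_0$. Hence $\mc E(F_f)=(\nabla f,A\nabla f)+\la c\zeta,\zeta\ra$, which gives \eqref{b2}. By \eqref{EL},
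\[
\mc E(F_f,U)=\la A\nabla f,\dd U\ra+\la c\zeta,\dd U\ra .
\]
By \eqref{ibp}, and because $\nabla^*A\nabla f$ sums to zero,
\[
\dd^*(A\nabla f)=\sum_x(\nabla^*A\nabla f)(x)\,g_x(\eta(x))=Y(\mc Af)+\sum_x\chi(x)\mc Af(x)\,v_x .
\]
Lemma \ref{static} ii) now gives \eqref{b3}. In the Poisson case $v_x=0$, and we use Lemma \ref{loc} ii) in the same identities.

Finally, by \eqref{EL} the matrix $\alpha\mapsto\la c(\alpha+\dd\psi(\alpha))\ra$ is within $\eps$ of $A$. Its symmetric part is the required $A^\eps$.
\end{proof}

\subsection{Proof of the localization lemma, part $i)$}

Let $\mc H=\dd^*\dd$, so that $-\mc H$ generates the zero-range process with $c_e\equiv1$. We begin with the Bochner inequality: for finitely supported $U$,
\begin{equation}
\label{boch}
\sum_{e,e'}\|\dd_{e'}\dd_eU\|^2\le\|\mc HU\|^2 .
\end{equation}
Let $a_xF(\eta)=F(\eta+\delta_x)$. By \eqref{ibp}, $a_x^*F(\eta)=g_x(\eta(x))F(\eta-\delta_x)$. Operators at different sites commute, and
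\[
a_xa_x^*-a_x^*a_x=\kappa_x:=g_x(\eta(x)+1)-g_x(\eta(x))\ge0 .
\]
With $\ell=\nabla^*\nabla$ we have $\mc H=\sum_{x,y}\ell(x,y)a_x^*a_y$. Commuting the two middle factors in $\mc H^2$, we obtain
\[
\|\mc HU\|^2=\sum_{e,e'}\|\dd_{e'}\dd_eU\|^2+\sum_x\Big\la\kappa_x\Big(\sum_y\ell(x,y)a_yU\Big)^2\Big\ra ,
\]
which proves \eqref{boch}.

A \emph{local rule of forms} assigns to each bond $e$ a form $\zeta^e$ whose components satisfy the three conditions on $\psi^e$ and vanish on bonds not contained in $B(e,r)$. We again write $\zeta(\alpha)=\sum_e\alpha(e)\zeta^e$.

\medskip
\noindent\emph{Claim.} Let $\zeta$ be a local rule of forms with $\la\zeta^e\ra=0$, and let $\eps>0$. There is a local rule $\psi$, with $\la\psi^e\ra=0$ and $\la\dd\psi^e\ra=0$, such that $\|\Pi\zeta(\alpha)-\dd\psi(\alpha)\|\le\eps|\alpha|$ for all $\alpha$ and all sufficiently large systems.
\medskip

The claim implies the lemma. Suppose that $\xi_j$ in \eqref{it} is within $\eps|\alpha|$ of $\dd\psi(\alpha)$ for a local rule $\psi$. The centered versions $\zeta^e$ of the forms $c(1_e+\dd\psi^e)$ are a local rule of forms, and $\xi_{j+1}$ is within $2\eps|\alpha|$ of $\dd\psi(\alpha)-\Lambda^{-1}\Pi\zeta(\alpha)$. By the claim and induction, each $\xi_j$ can be approximated with any prescribed accuracy. The convergence of \eqref{it} is uniform over all systems, so the same is true of $\xi(\alpha)$.

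We prove the claim in two steps. Constants may now depend on the rule $\zeta$.

\medskip
\noindent\emph{Step 1: cutoff in time.} Define
\[
\Psi=\int_0^Te^{-t\mc H}\dd^*\zeta(\alpha)\,dt .
\]
This function is in $L^4(\nu)$, hence in $\mc D$. Let $F$ be finitely supported and put $U=e^{-T\mc H}F$. Since particles are conserved, $U$ is finitely supported too. We have
\[
\la\zeta(\alpha)-\dd\Psi,\dd F\ra=\la\zeta(\alpha),\dd U\ra .
\]
The spectral theorem gives $\|\dd U\|\le\|\dd F\|$ and $\|\mc HU\|\le T^{-1/2}\|\dd F\|$.

Each component $\zeta(\alpha)_e$ is centered and depends on a bounded number of sites, and $\sum_e\|\zeta(\alpha)_e\|_4^2\le C|\alpha|^2$. We apply Lemma \ref{static} i) to each pair $\zeta(\alpha)_e$, $\dd_eU$, and then use \eqref{boch}. For large $|V|$ this gives
\begin{align*}
|\la\zeta(\alpha),\dd U\ra|&\le\sum_e\|\zeta(\alpha)_e\|_4\big(\delta\|\dd_eU\|+K\|\dd(\dd_eU)\|\big)\\
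&\le C|\alpha|\big(\delta\|\dd U\|+K\|\mc HU\|\big)\le C|\alpha|(\delta+KT^{-1/2})\|\dd F\| .
\end{align*}
Choosing first $\delta$ and then $T$, independently of the system, we obtain
\[
\|\Pi\zeta(\alpha)-\dd\Psi\|\le\eps|\alpha|/2 .
\]

\noindent\emph{Step 2: cutoff in space.} By \eqref{Lq}, $h^e=\dd^*\zeta^e$ is a local rule, say of range $r$. For $s\ge r$ put
\[
\mc H_s=\sum_{e'\subset B(e,s)}\dd_{e'}^*\dd_{e'},\qquad\psi_s^e=\int_0^Te^{-t\mc H_s}h^e\,dt .
\]
Each $\psi_s$ is a local rule of centered functions. For a given system, $\psi_s(\alpha)=\Psi$ when $s$ is large.

Run the processes generated by $-\mc H_s$ and $-\mc H_{s+1}$ under the basic coupling, from a common configuration with law $\nu$. Let $q_x(t)$ be the expected absolute difference of their occupation numbers at $x$. Both processes are stationary, so $q_x\le C$. If $x\in B(e,s-1)$, all bonds at $x$ are active in both processes. Uncoupled jumps out of $x$ then reduce the difference at $x$, and uncoupled jumps from $y$ to $x$ have mean rate at most $\Lambda q_y$. Therefore
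\[
q_x(t)\le\Lambda\int_0^t\sum_{y\sim x}q_y(t')\,dt'.
\]
Iterating, $q_x(t)\le C(\Lambda^2T)^{s-r}/(s-r)!$ for $x\in B(e,r)$ and $t\le T$. Since $\|h^e\|_8\le C$, H\"older's inequality yields
\[
\|\psi^e_{s+1}-\psi^e_s\|_4\le\theta_s:=CT\Big(\frac{(\Lambda^2T)^{s-r}}{(s-r)!}\Big)^{1/8}.
\]
The form $\dd(\psi^e_{s+1}-\psi^e_s)$ lives on the bonds that meet $B(e,s+1)$, and each bond meets at most $C^s$ of these balls. By \eqref{Lq},
\[
\|\dd\psi_{s+1}(\alpha)-\dd\psi_s(\alpha)\|\le C^s\theta_s|\alpha| .
\]
The series $\sum_sC^s\theta_s$ converges. So there is $s$, independent of the system, with $\|\dd\Psi-\dd\psi_s(\alpha)\|\le\eps|\alpha|/2$.

Finally, subtract from $\psi^e_s$ the linear function given by \eqref{mean}. The result is still a local rule of centered functions. This operation replaces $\dd\psi_s(\alpha)$ by its projection on $\mc X_0$, which does not increase the distance to $\Pi\zeta(\alpha)\in\mc X_0$. The claim is proved.

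\subsection{Proof of the localization lemma, part $ii)$}

As in Meyers' estimate \cite{Mey}, we play the contraction of \eqref{it} against its growth in a stronger norm. Here the stronger norm gives a large weight to slowly varying modes.

In the Poisson case $g_x(k)=k/\rho(x)$ and $\chi=\rho$. Let $\phi_i$ be a basis of eigenfunctions of $\rho^{-1}\nabla^*\nabla$, orthonormal for $(\cdot,\cdot)_\chi$, with eigenvalues $\lambda_i\le C$. Put $D_x=a_x-1$ and $b_i=\sum_x\rho(x)\phi_i(x)D_x$. Then
\[
b_ib_j^*-b_j^*b_i=\delta_{ij},\qquad\dd F=\sum_i\nabla\phi_i\otimes b_iF,\qquad(\nabla\phi_i,\nabla\phi_j)=\lambda_i\delta_{ij}.
\]
The polynomials $\Psi_{\mathbf n}=\prod_i(n_i!)^{-1/2}(b_i^*)^{n_i}1$ are the orthonormal basis of the Poisson chaos decomposition. They are eigenfunctions of $\mc H$, with eigenvalues $\lambda(\mathbf n)=\sum_in_i\lambda_i$. Define
\[
w_i=\big(\lambda_i+|V|^{-1}\big)^{-1/4},\qquad\mc W=\sum_iw_ib_i^*b_i,\qquad\|F\|_w^2=\sum_iw_i\|b_iF\|^2,
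\]
and extend this seminorm to forms by summing the squares over the components.

We first bound multiplication by $c_e$. Applying \eqref{sup} on spectral subspaces gives $\sum_{\lambda_i\le\mu}\phi_i(x)^2\le C\sqrt\mu$ for $\mu\ge|V|^{-1}$. Summing over dyadic values of $\mu$, we get $\sum_iw_i\phi_i(x)^2\le C$. Moreover,
\[
b_i(c_eF)=c_eb_iF+\sum_{x\in S_e}\rho(x)\phi_i(x)(D_xc_e)(F+D_xF),
\]
and $\|D_xF\|\le C\|F\|_w$ because $w_i\ge1/C$. Therefore
\begin{equation}
\label{mult}
\|c\zeta\|_w\le C(\|\zeta\|_w+\|\zeta\|).
\end{equation}

Next we show that
\begin{equation}
\label{proj}
\|\Pi_0\zeta\|_w\le2\|\zeta\|_w .
\end{equation}
The space of forms is the orthogonal sum of $\ker\nabla^*\otimes L^2(\nu)$ and of blocks $\mc B_{\mathbf n}$, where $\mc B_{\mathbf n}$ has the orthonormal basis
\[
\lambda_i^{-1/2}\nabla\phi_i\otimes\Psi_{\mathbf n-\delta_i},\qquad i\text{ such that }n_i\lambda_i>0 .
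\]
Both $\mc W$ and $\Pi_0$ respect this decomposition, and $\Pi_0$ vanishes except on the blocks with $\sum_in_i\ge2$. On such a block, $\Pi_0$ projects on $\dd\Psi_{\mathbf n}$, whose coordinates are $\sqrt{n_i\lambda_i}$. The operator $\mc W$ is diagonal there, with entries $W-w_i$, where $W=\sum_jn_jw_j$. The squared norm of $\Pi_0$ on this block, for $\|\cdot\|_w$, is thus
\[
\frac1{\lambda(\mathbf n)^2}\Big(\sum_in_i\lambda_i(W-w_i)\Big)\Big(\sum_i\frac{n_i\lambda_i}{W-w_i}\Big)\le\frac1{\lambda(\mathbf n)}\sum_in_i\lambda_i\frac W{W-w_i},
\]
with sums over the indices of the basis. The indices with $w_i\le W/2$ contribute at most $2$. At most one index has $w_i>W/2$. For this index $n_i=1$, and there is $j\ne i$ with $n_j\ge1$. Necessarily $w_j<w_i$, so $\lambda_j>\lambda_i$. Since $\lambda(\lambda+|V|^{-1})^{-1/4}$ is increasing in $\lambda$,
\[
\lambda_i\frac W{W-w_i}\le\frac{2\lambda_iw_i}{w_j}\le2\lambda_j\le2\lambda(\mathbf n).
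\]
This proves \eqref{proj}.

By \eqref{mult} and \eqref{proj}, the iterates \eqref{it} satisfy $\|\xi_j\|_w\le C^j|\alpha|$. Write $\xi_j=\xi'+\xi''$, where $\xi'$ is the part in the blocks with $\lambda(\mathbf n)>\mu$. Then $\xi'=\dd\psi$ with $\|\psi\|\le\mu^{-1/2}\|\xi_j\|\le C\mu^{-1/2}|\alpha|$. On the blocks that carry $\xi''$ we have $\sum_in_i\ge2$ and $\lambda(\mathbf n)\le\mu$, so $\mc W\ge(2\mu)^{-1/4}$ there. Hence
\[
\|\xi(\alpha)-\dd\psi\|\le\big(\Lambda(1-\Lambda^{-1})^j+C^j(2\mu)^{1/8}\big)|\alpha| .
\]
We may assume $C\ge2$. Taking for $j$ the largest integer with $C^j\le\mu^{-1/16}$ finishes the proof.

\begin{thebibliography}{99}

\bibitem{Ald} D. Aldous, The continuum random tree III, Ann. Probab. 21 (1993).

\bibitem{BS} K. Bannai and M. Sasada, Varadhan's decomposition of shift-invariant closed $L^2$-forms for large scale interacting systems on the Euclidean lattice, arXiv:2111.08934.

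\bibitem{BB} N. Berger and M. Biskup, Quenched invariance principle for simple random walk on percolation clusters, Probab. Theory Related Fields 137 (2007).

\bibitem{BCDP} A.-S. Boudou, P. Caputo, P. Dai Pra and G. Posta, Spectral gap estimates for interacting particle systems via a Bochner-type identity, J. Funct. Anal. 232 (2006).

\bibitem{BR} T. Brox and H. Rost, Equilibrium fluctuations of stochastic particle systems: the role of conserved quantities, Ann. Probab. 12 (1984).

\bibitem{Ch1} C.-C. Chang, Equilibrium fluctuations of gradient reversible particle systems, Probab. Theory Related Fields 100 (1994).

\bibitem{Ch2} C.-C. Chang, Equilibrium fluctuations of nongradient reversible particle systems, in \emph{Nonlinear Stochastic PDEs}, Springer, 1996.

\bibitem{Cr} D. A. Croydon, Scaling limits of stochastic processes associated with resistance forms, Ann. Inst. H. Poincar\'e Probab. Statist. 54 (2018).

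\bibitem{DM} G. Dal Maso, \emph{An Introduction to $\Gamma$-Convergence}, Birkh\"auser, 1993.

\bibitem{DMMY} I. Djankovi\'c, M. Markering, J. Miller and Y. Yuan, The scaling limit of random walk and the intrinsic metric on planar critical percolation, arXiv:2604.14122.

\bibitem{Fag} A. Faggionato, Random walks and exclusion processes among random conductances on random infinite clusters: homogenization and hydrodynamic limit, Electron. J. Probab. 13 (2008).

\bibitem{FM} A. Faggionato and F. Martinelli, Hydrodynamic limit of a disordered lattice gas, Probab. Theory Related Fields 127 (2003).

\bibitem{Fun} T. Funaki, Equilibrium fluctuations for lattice gas, in \emph{It\^o's Stochastic Calculus and Probability Theory}, Springer, 1996.

\bibitem{FGW} T. Funaki, C. Gu and H. Wang, Quantitative homogenization and hydrodynamic limit of non-gradient exclusion process, arXiv:2404.12234.

\bibitem{GJ} P. Gon\c{c}alves and M. Jara, Density fluctuations for a zero-range process on the percolation cluster, arXiv:0806.0362.

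\bibitem{GMN} C. Gu, J.-C. Mourrat and M. Nitzschner, Quantitative equilibrium fluctuations for interacting particle systems, arXiv:2401.10080.

\bibitem{GY} C. Gu and L. Yang, Relaxation to equilibrium of conservative dynamics II: non-gradient exclusion processes, arXiv:2509.20797.

\bibitem{Jar} M. Jara, Hydrodynamic limit for a zero-range process in the Sierpinski gasket, Comm. Math. Phys. 288 (2009).

\bibitem{KL} C. Kipnis and C. Landim, \emph{Scaling Limits of Interacting Particle Systems}, Springer, 1999.

\bibitem{Lu} S. Lu, Equilibrium fluctuations of a one-dimensional nongradient Ginzburg-Landau model, Ann. Probab. 22 (1994).

\bibitem{LPP} R. Lyons, R. Pemantle and Y. Peres, Conceptual proofs of $L\log L$ criteria for mean behavior of branching processes, Ann. Probab. 23 (1995).

\bibitem{MP} P. Mathieu and A. Piatnitski, Quenched invariance principles for random walks on percolation clusters, Proc. R. Soc. A 463 (2007).

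\bibitem{Mey} N. G. Meyers, An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations, Ann. Scuola Norm. Sup. Pisa 17 (1963).

\bibitem{Qua} J. Quastel, Bulk diffusion in a system with site disorder, Ann. Probab. 34 (2006).

\bibitem{Sav} A. Savu, Closed and exact functions in the context of Ginzburg-Landau models, arXiv:math/0506002.

\bibitem{Soa} P. M. Soardi, \emph{Potential Theory on Infinite Networks}, Lecture Notes in Math. 1590, Springer, 1994.

\bibitem{Var} S. R. S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions II, Pitman Res. Notes Math. Ser. 283, Longman, 1993.

\bibitem{VY} S. R. S. Varadhan and H.-T. Yau, Diffusive limit of lattice gas with mixing conditions, Asian J. Math. 1 (1997).

\end{thebibliography}

\end{document}
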